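\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb}
\def\R{\mathbb R}
\def\L{\mathcal L}
\def\J{\mathcal J}
\def\ep{\varepsilon}
\def\Op{\Omega^+}
\def\Os{\Omega^*}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sing}{Sing}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{corol}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Stable free boundaries in Orlicz spaces]
{Stable weak solutions of a free boundary problem in Orlicz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study stable weak solutions of the free boundary problem associated with
$\int_\Omega G(|\nabla u|)+\lambda\chi_{\{u>0\}}\,dx$, $\Omega\subset\R^N$, for every
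$G$ satisfying Lieberman's condition. We assume no nondegeneracy, no density of
$\{u=0\}$ and no bound on the singular set. We prove that, outside a closed set of
dimension strictly less than $N-2$, the whole free boundary consists locally of at most
two ordered $C^{1,\alpha}$ graphs on which Bernoulli's condition holds classically. In
the plane there are no singular points. The result applies to minimizers, to one-sided
minimizers and to limits of minimal solutions of the singular perturbation problem of
combustion theory. The main step is a sheeting theorem, valid in all dimensions, whose
proof uses no monotonicity formula.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with nonnegative critical points of
\[
\J(u)=\int_\Omega G(|\nabla u|)+\lambda\chi_{\{u>0\}}\,dx,
\]
where $\Omega\subset\R^N$ is open, $N\ge2$, $\lambda>0$ and $G(t)=\int_0^tg$. Formally
they solve
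\begin{equation}\label{fbp}
\begin{cases}
\L u:=\dv\Big(g(|\nabla u|)\dfrac{\nabla u}{|\nabla u|}\Big)=0&\text{in }\Op:=\{u>0\},\\
|\nabla u|=\lambda^*&\text{on }\Gamma:=\Omega\cap\partial\{u>0\},
\end{cases}
\end{equation}
with $\lambda^*g(\lambda^*)-G(\lambda^*)=\lambda$. Our only hypothesis on the positive
function $g\in C^1(0,\infty)$ is that of Lieberman \cite{Li},
\begin{equation}\label{cond}
0<\delta\le b(t):=\frac{tg'(t)}{g(t)}\le g_0\qquad\text{for all }t>0 .
\end{equation}

The theory began with Alt and Caffarelli \cite{AC} for the Laplacian. It was extended
to uniformly elliptic operators in \cite{ACF}, to the $p$-Laplacian in \cite{DP1}, and
to the class \eqref{cond} by Mart\'inez and Wolanski \cite{MW1}. They proved that the
free boundary of a minimizer is $C^{1,\alpha}$ outside an $\mathcal H^{N-1}$-null set.
They also treated nondegenerate weak solutions, with a view to singular perturbation
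problems, and applied this in \cite{MW2} to limits of minimal solutions. For such limits
the set $\{u=0\}$ is not known to have positive density, and regularity is obtained only
near almost every point of the reduced boundary. Two questions remain. How small is the
singular set? And what does the free boundary look like where $\{u=0\}$ is thin?

The first question has been studied for minimizers. For the Laplacian, Weiss'
monotonicity formula \cite{W} reduces it to the classification of cones, completed in
\cite{O}. For degenerate operators there are planar results under restrictions on $g$
\cite{DP2,M}. Recently De Rosa, Neumayer and Yu \cite{DNY} proved that the singular set
of a minimizer has codimension greater than two, both for uniformly convex anisotropic
integrands and for the $p$-Laplacian. They use a continuity argument in the space of
integrands, which depends on minimality.

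The difficulty in the second question is the function $\lambda^*|x_N|$. Solutions close
to it may have many small necks joining the two half-spaces, and one would like stability
to exclude them. For the Laplacian, stable solutions are nondegenerate \cite{KW}, and
entire classical stable solutions are one-dimensional for $N=3$ \cite{CFFS}, $N=4$
\cite{FS} and $N=5,6$ \cite{LZ}. These classification theorems use Weiss' formula and
hold below the first dimension with a singular stable cone. Perron's solutions for the
Laplacian in the plane are studied in \cite{AFS}.

Here we address both questions in every dimension and for every $g$ satisfying
\eqref{cond}. On $\Os:=\{x\in\Op:\nabla u(x)\ne0\}$ we write
\[
q=|\nabla u|,\quad n=\frac{\nabla u}q,\quad
a_{ij}=\frac{g(q)}q\big(\delta_{ij}+(b(q)-1)n_in_j\big),\quad
\langle X,Y\rangle=a_{ij}X_iY_j,\quad \|X\|^2=\langle X,X\rangle,
\]
and $S=q^2\sum_k\|\nabla n_k\|^2$. Integrals containing $S$ or
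$\langle\cdot,\cdot\rangle$ are taken over $\Os$.

\begin{defi}\label{weak}
A continuous function $u\ge0$ is a stable weak solution in $\Omega$ if
\begin{enumerate}
\item $\L u=0$ in $\Op$.
\item $\limsup_{\Op\ni x\to x_0}q(x)\le\lambda^*$ for every $x_0\in\Gamma$.
\item For every compact $K\subset\Omega$,
$\int_{K\cap\{0<u<t\}}qg(q)\,|q-\lambda^*|\,dx=o(t)$ as $t\to0$.
\item Whenever $\psi=\Psi(x,\nabla u)$, with $\Psi$ locally Lipschitz and zero for $x$
outside a compact subset of $\Omega$,
\begin{equation}\label{stab}
\int S\,\psi^2\,dx\le\int q^2\|\nabla\psi\|^2\,dx .
\end{equation}
\end{enumerate}
\end{defi}

Conditions (1) and (2) are taken from \cite{MW1}. Condition (3) is Bernoulli's condition
in an averaged form. Condition (4) is stability in the form of Sternberg and Zumbrun
\cite{SZ}, which makes no reference to $\Gamma$. Classical stable solutions satisfy the
definition (Remark \ref{classical}). So does $\lambda^*|x_N|$, and therefore two sheets
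must be allowed at regular points.

A constant is \emph{universal} if it depends only on $N,\delta,g_0$. The universal
constants $\alpha$ and $C_0$ below are fixed in Section \ref{secreg}.

\begin{defi}\label{regular}
A point $x_0\in\Gamma$ is regular at scale $r$ if $B_r(x_0)\subset\Omega$ and, after a
rotation, $\Op\cap B_r(x_0)$ is the disjoint union of one or both of the sets
\[
U_+=B_r(x_0)\cap\{x_N>f_+(x')\},\qquad U_-=B_r(x_0)\cap\{x_N<f_-(x')\},
\]
where $|\nabla f_\pm|\le1$, $r^\alpha[\nabla f_\pm]_{\alpha}\le C_0$,
\[
|\nabla u\mp\lambda^*e_N|\le\lambda^*/2\ \text{ in }U_\pm,\qquad
r^\alpha[\nabla u]_{\alpha,U_\pm}\le C_0\lambda^*,
\]
and $|\nabla u|=\lambda^*$ on the graphs. We denote by $\Sing_r$ the set of points of
$\Gamma$ that are not regular at scale $r$, and put $\Sing=\bigcap_{r>0}\Sing_r$.
\end{defi}

The set $\Sing$ is closed in $\Omega$. Our main theorem is the following.

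\begin{teo}\label{main}
There are universal constants $\gamma,c,C>0$ such that every stable weak solution has
the following properties.
\begin{enumerate}
\item[(a)] If $0\in\Gamma$ and $B_4\subset\Omega$, then
\[
\big|\{x:\dist(x,B_1\cap\Sing_r)<r\}\big|\le Cr^{2+\gamma}\qquad\text{for }0<r<1 .
\]
In particular $\Sing=\emptyset$ if $N=2$, and $\dim_{\mathcal H}\Sing\le N-2-\gamma$ if
$N\ge3$.
\item[(b)] $\sup_{B_r(x_0)}u\ge c\lambda^*r$ whenever $x_0\in\Gamma$ and
$B_r(x_0)\subset\Omega$.
\item[(c)] If $x_0\in\Gamma$ and $\liminf_{r\to0}r^{-N}|B_r(x_0)\cap\{u=0\}|=0$, then
$x_0\notin\Sing$.
\end{enumerate}
\end{teo}

By (c), the points where the density hypothesis fails are all regular. The theorem rests
on an analogue of the sheeting theorem of Schoen and Simon \cite{SS}.

\begin{teo}\label{sheet}
There is a universal $\ep_0>0$ with the following property. Let $u$ be a stable weak
solution in $B_2$ with $0\in\Gamma$, and suppose that for some unit vector $e$
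\[
\big|\big\{x\in B_1:\dist\big(\nabla u(x)/\lambda^*,\{0,e,-e\}\big)>\ep_0\big\}\big|
\le\ep_0 .
\]
Then $0$ is regular at scale $1/8$.
\end{teo}

Next we verify Definition \ref{weak} for functions about whose free boundary nothing is
known in advance. We call $u$ a \emph{downward minimizer} if $\J(u)\le\J(u-m)$ for every
Lipschitz $m$ with compact support in $\Omega$ and $0\le m\le u$, both integrals being
taken over the support of $m$.

\begin{teo}\label{down}
A continuous downward minimizer $u\ge0$ that satisfies {\rm(1)} and {\rm(2)} is a stable
weak solution.
\end{teo}

Finally, let $\beta\ge0$ be Lipschitz, supported in $[0,1]$, with $\int\beta=\lambda$.
Put $\beta_\ep(s)=\ep^{-1}\beta(s/\ep)$. We say that a solution $u^\ep\ge0$ of
\begin{equation}\label{Pe}
\L u^\ep=\beta_\ep(u^\ep)
\end{equation}
is \emph{minimal} if, in every smooth $\Omega'\subset\subset\Omega$, it is the only
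solution $h$ with $0\le h\le u^\ep$ and $h=u^\ep$ on $\partial\Omega'$. Uniform Lipschitz
bounds for bounded families of solutions are proved in \cite[Section 3]{MW2}.

\begin{teo}\label{flame}
Let $\ep_j\to0$, and let $u^{\ep_j}$ be minimal solutions of \eqref{Pe} that are locally
uniformly Lipschitz and converge locally uniformly to $u$. Then $u$ is a stable weak
solution. Hence Theorem \ref{main} applies to its whole free boundary.
\end{teo}

Minimizers satisfy (1) and (2), and their zero set has positive density on $\Gamma$
\cite{MW1}, so two sheets cannot touch. Thus the estimate of \cite{DNY} extends to the
whole class \eqref{cond}.

\begin{corol}
The free boundary of a nonnegative minimizer of $\J$ is a $C^{1,\alpha}$ curve if $N=2$.
If $N\ge3$, it is a $C^{1,\alpha}$ surface outside a closed set of dimension at most
$N-2-\gamma$.
\end{corol}

We do not determine, for a given $G$, the first dimension in which singular points
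occur. In particular, we do not prove that minimizers for the $p$-Laplacian are
classical in $\R^3$. Nor do we treat limits of solutions of \eqref{Pe} that are stable
but not minimal.

\subsection*{Outline of the paper and technical comments}
Section \ref{secprop} collects facts about solutions in their positivity set. They
include a Hardy inequality that replaces all integration by parts on $\Gamma$.

Section \ref{secdown} proves Theorem \ref{down}. The competitors $(u-t\phi)^+$ go back
to the planar theory in \cite{AC}. With a suitable $\phi$ they give a bound for the
second derivatives up to $\Gamma$, even when $g(t)/t$ is unbounded near $0$. Section
\ref{secflame} proves Theorem \ref{flame}.

Section \ref{seccacc} contains the central estimate, Theorem \ref{tilt}. Testing
stability with the tilt of the normal is an idea of \cite{SS}, used for phase
transitions in \cite{T} and for the Bernoulli problem in \cite{FS,LZ}. This test gives no
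pointwise control of the second derivatives in the plane spanned by $e$ and $\nabla u$.
We recover them by adding a small multiple of $|q-\lambda^*|$ to the test function. The
resulting cross term is small because $\nabla q$ and the gradient of the tilt are almost
orthogonal for $\langle\cdot,\cdot\rangle$.

Section \ref{secreg} proves Theorems \ref{sheet} and \ref{main}. Obtaining a sheeting
theorem by De Giorgi iteration is an idea of Bellettini \cite{B} for minimal
hypersurfaces.

\section{Properties of solutions in the positivity set}\label{secprop}

In this section we fix notation and prove the estimates that do not involve stability.

Replacing $u$ by $u/\lambda^*$ and $g(t)$ by $g(\lambda^*t)/g(\lambda^*)$, we assume
from now on that $\lambda^*=1$ and $g(1)=1$. Then
$\min\{t^\delta,t^{g_0}\}\le g(t)\le\max\{t^\delta,t^{g_0}\}$. We put
\[
\sigma=g(q)n\quad(\sigma=0\text{ where }q=0),\qquad P(t)=tg(t)-G(t)-\lambda .
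\]
Thus $P'(t)=tg'(t)$, $P(0)=-\lambda$ and $P(1)=0$. When no argument is shown, $g,b,P$
are evaluated at $q$. Definition \ref{weak} is invariant under
$u\mapsto u(x_0+r\,\cdot)/r$.

We use the following facts about $\L v=0$ from \cite{Li} and \cite[Section 2]{MW1}, all
with universal constants. The comparison principle holds. Nonnegative solutions satisfy
Harnack's inequality. One has $\sup_{B_{r/2}}|\nabla v|\le Cr^{-1}\sup_{B_r}|v|$, and
solutions with bounded gradient satisfy interior $C^{1,\alpha}$ estimates. For large
$A$, positive multiples of $e^{-A|x|^2}$ are subsolutions in $B_1\setminus B_{1/2}$.

Let $u$ satisfy (1). In $\Os$ the coefficients $a_{ij}$ are continuous and have
universally bounded ellipticity ratio. By difference quotients and
\cite[Chapter 9]{GT}, $u\in W^{2,s}_{loc}(\Os)$ for all $s<\infty$, and
\begin{equation}\label{lin}
a_{ij}u_{ij}=0,\qquad \partial_i(a_{ij}\partial_ju_k)=0\qquad\text{in }\Os .
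\end{equation}
The strong maximum principle, applied to a directional derivative, gives:
\begin{equation}\label{smp}
\text{a solution is affine near any point where $q$ has a positive local maximum.}
\end{equation}
Since $\nabla u_k=n_k\nabla q+q\nabla n_k$ and $\sum_kn_k\nabla n_k=0$, testing
\eqref{lin} with $\zeta n_k$ gives
\begin{equation}\label{qeq}
\int\langle\nabla q,\nabla\zeta\rangle+\frac Sq\,\zeta=0
\end{equation}
for bounded $\zeta\in W^{1,2}$ with compact support in $\Os$. We define the measure
\[
d\mu=\chi_{\Os}\sum_k\|\nabla u_k\|^2\,dx=\chi_{\Os}\big(\|\nabla q\|^2+S\big)\,dx .
\]

\begin{lema}\label{alg}
At almost every point of $\Os$, for every orthonormal basis $v_1,\dots,v_N$,
\[
\|D^2u\,v_N\|^2\le C\sum_{k<N}\|D^2u\,v_k\|^2,
\]
with $C$ universal. In particular $\|\nabla q\|^2\le CS$.
\end{lema}

\begin{proof}
In this basis, the first $N-1$ columns of the symmetric matrix $D^2u$ contain every
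entry except the last diagonal one. That entry is controlled by the others through
$a_{ij}u_{ij}=0$. For the last assertion take $v_N=n$.
\end{proof}

\begin{lema}\label{lip}
If $u$ satisfies {\rm(1)} and {\rm(2)}, $0\in\Gamma$ and $B_{2r}\subset\Omega$, then
$q\le L$ in $B_r$, with $L\ge2$ universal.
\end{lema}

\begin{proof}
Let $x\in\Op\cap B_r$ and $d=\dist(x,\Gamma)=|x-y|$, with $y\in\Gamma$. By Harnack's
inequality $u$ is comparable to $u(x)$ in $B_{d/2}(x)$. Comparison with the exponential
barrier gives $u(z)\ge c\,u(x)|z-y|/d$ on the segment from $x$ to $y$. By (2),
$u(x)\le Cd$. The interior gradient estimate finishes the proof.
\end{proof}

In particular $u$ is locally Lipschitz. We shall often use that
\begin{equation}\label{parts}
\int_{\Op}\sigma\cdot\nabla m=0
\end{equation}
if $m\in W^{1,1}(\Op)$ vanishes outside a compact subset of $\Omega$ and $|m|\le Cu$.
Indeed, $(m^\pm-s)^+$ has compact support in $\Op$ for $s>0$. Taking
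$m=\eta\min\{u,t\}$ with $0\le\eta\in C_0^1(\Omega)$, we get
\begin{equation}\label{flux}
\int_{\{u<t\}}\eta\,qg\le t\int g\,|\nabla\eta| .
\end{equation}
The same test function gives \eqref{flux} for every nonnegative Lipschitz subsolution.

\begin{lema}\label{conv}
Let $u_j\ge0$ be locally uniformly Lipschitz, satisfy \eqref{flux}, and converge locally
uniformly to $u$. Suppose that $\L u_j=0$ near each compact subset of $\{u>0\}$ for
large $j$. Then $\nabla u_j\to\nabla u$ locally uniformly in $\{u>0\}$, and locally in
measure in $\Omega$. Here $g$ may depend on $j$, with $\delta$ and $g_0$ fixed.
\end{lema}

\begin{proof}
On $\{u>0\}$ use the interior $C^{1,\alpha}$ estimate. On a compact subset of $\{u=0\}$
we have $u_j<t$ for any given $t$ and large $j$, and we use \eqref{flux}.
\end{proof}

\begin{lema}\label{hardy}
Let $u$ satisfy {\rm(1)--(3)} and let $\mu$ be locally finite in $\Omega$. If $k>0$,
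$B_{2r}\subset\subset\Omega$ and $q\le L'$ in $B_{2r}$, then
\[
\int_{B_r\cap\{q>k\}}\frac{(q-1)^2}{u^2}\le
C(k,L',N,\delta,g_0)\big(\mu(B_{2r})+r^{N-2}\big).
\]
\end{lema}

\begin{proof}
Let $f=\eta F(q)$, where $\eta$ is a cutoff between $B_r$ and $B_{2r}$, and $F$ is
Lipschitz with $|F(q)|\le|q-1|$, $F=0$ on $[0,k/2]$ and $F=q-1$ on $[k,\infty)$. Using
$m=f^2\min\{u/s,1\}/(u+t)$ in \eqref{parts}, we find
\[
\int f^2qg\,\frac{\min\{u/s,1\}}{(u+t)^2}\le
\frac1{st}\int_{\{u<s\}}f^2qg+2\int\frac{g|f||\nabla f|}{u+t}.
\]
Let $s\to0$ and use (3). The Cauchy--Schwarz inequality then gives
$\int f^2qg\,(u+t)^{-2}\le4\int\frac gq|\nabla f|^2$. Now let $t\to0$.
\end{proof}

\section{The one-sided minimization problem}\label{secdown}

In this section we prove Theorem \ref{down}. So let $u$ be a downward minimizer
satisfying (1) and (2). The conclusion is qualitative, and constants here may depend on
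$u$, on $g$ and on a fixed open set $\Omega'\subset\subset\Omega$. Let $L'\ge1$ be a bound
for $q$ in $\Omega'$. Put
\[
B(p,z)=G(|p-z|)-G(|p|)+g(|p|)\frac p{|p|}\cdot z\ge0,\qquad \kappa=\min\{\delta,1/2\}.
\]
For bounded $p$ and $z$ we have $B\le C|z|^{1+\kappa}$, because $g(|p|)p/|p|$ is locally
$C^{0,\kappa}$. If moreover $p=\nabla u$ and $|p|\ge k>0$, then $B\le C_k|z|^2$, and
$B=\frac12(1+o(1))\|z\|^2$ uniformly as $z\to0$.

\begin{lema}\label{basic}
There is $C_1$ with the following property. Let $B^*(p,z)=B(p,z)$ for $|z|\le2L'$, and
$B^*(p,z)=C_1|z|^2$ otherwise. If $0\le\phi\in W^{1,2}(\Op)$ vanishes outside $\Omega'$
and $t>0$, then
\[
-\int_{\{0<u<t\phi\}}P\le\int_{\Op}B^*(\nabla u,t\nabla\phi).
\]
\end{lema}

\begin{proof}
If $m$ is Lipschitz with compact support and $0\le m\le u$, minimality and \eqref{parts}
give
\begin{equation}\label{breg}
0\le\int_{\Op}B(\nabla u,\nabla m)-\lambda\chi_{\{m=u\}} .
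\end{equation}
The integrand equals $P$ almost everywhere on $\{m=u\}$.

Now let $m=\min\{u,t\phi\}$, extended by zero; then $m\in W^{1,2}(\R^N)$. Let $O$ be the
set where the maximal function of $|\nabla m|$ exceeds $4L'$. The weak type estimate and
Lipschitz truncation \cite{AF} give
\[
|O|\le C\int_{\{|\nabla m|>2L'\}}|\nabla m|^2
\le C\int_{\{t|\nabla\phi|>2L'\}}t^2|\nabla\phi|^2,
\]
and a function $\tilde m$ with $|\nabla\tilde m|\le CL'$ that equals $m$ almost
everywhere outside $O$. Fix $0\le\varpi\in C_0^1(\Omega)$ with $\varpi\ge u$ in
$\Omega'$, and apply \eqref{breg} to $\min\{\tilde m^+,u,\varpi\}$. Outside $O$ this
function equals $m$, and $|\nabla m|\le4L'$. On $O$ all the integrands involved are
bounded. The lemma follows.
\end{proof}

\begin{lema}\label{first}
Condition {\rm(3)} holds, and $|K\cap\{0<u<t\}|\le C_Kt$ for compact $K\subset\Omega$.
\end{lema}

\begin{proof}
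Take $\Omega'\supset K$ and a cutoff $\phi=\eta$ equal to $1$ on $K$. Then
$-\int_{\{0<u<t\eta\}}P\le Ct^{1+\kappa}$. By (2) and \eqref{flux},
$\int_{\{0<u<t\eta\}}P^+=o(t)$. Since $|P|\ge c|q-1|$, we obtain
$\int_{K\cap\{0<u<t\}}|q-1|=o(t)$, which gives (3). The second assertion follows from
$1\le C(qg+|q-1|)$ and \eqref{flux}.
\end{proof}

\begin{lema}\label{bochner}
Let $\eta\in C_0^1(\Omega')$, $0\le\eta\le1$, and $\Lambda=1+\sup|\nabla\eta|$. For
$0<\ep<1$ and $t>0$,
\[
(1-\ep)\int_{\{u>t\}}\eta^2d\mu+\frac c{t^2}\int_{\{0<u<t\eta\}}(q-1)^2
\le-\frac2{t^2}\int_{\{0<u<t\eta\}}P+C_\ep\Lambda^2 .
\]
\end{lema}

\begin{proof}
For Lipschitz $\xi\ge0$ with compact support in $\Op$, \eqref{qeq} with
$\zeta=(q-k)^+\xi$ reads
\[
\int_{\{q>k\}}\Big(\|\nabla q\|^2+\Big(1-\frac kq\Big)S\Big)\xi
=-\int(q-k)^+\langle\nabla q,\nabla\xi\rangle .
\]
Taking for $\xi$ the square of a cutoff, using Young's inequality and letting $k\to0$,
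we see that $\mu$ is locally finite in $\Op$.

Next let $\xi=\xi(x,u)$, with $\xi_u$ Lipschitz. We have
$(q-k)^+\langle\nabla q,\nabla u\rangle=\sigma\cdot\nabla\int_1^q(s-k)^+b(s)\,ds$.
Integrating this term by parts and letting $k\to0$, we get
\begin{equation}\label{boch}
\int\xi\,d\mu=-\int q\langle\nabla q,\nabla_x\xi\rangle+\int Q\,\sigma\cdot\nabla(\xi_u),
\qquad Q=\int_1^qsb(s)\,ds .
\end{equation}
Let $\theta\in C^{1,1}$ vanish on $[0,s]$, with $\theta''=s^{-1}\chi_{(s,2s)}$. Choose
$\xi=\eta^2-w^2$, where $w=(\eta-\theta(u)/t)^+$. Then $\nabla_x\xi=2(\eta-w)\nabla\eta$
and $(\eta-w)^2\le\xi$. So the first term on the right of \eqref{boch} is at most
$\ep\int\xi\,d\mu+C_\ep\Lambda^2$. Moreover
\[
\sigma\cdot\nabla(\xi_u)=\frac2t\,w\,\theta''qg+
\chi_{\{w>0\}}\Big(\frac2t\,\theta'\sigma\cdot\nabla\eta-\frac2{t^2}\,\theta'^2qg\Big).
\]
Let $s\to0$. By Lemma \ref{first}, the first of these three terms contributes nothing in
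the limit, and the second contributes at most $C\Lambda$. Hence
\[
(1-\ep)\int_{\{u>t\}}\eta^2d\mu\le-\frac2{t^2}\int_{\{0<u<t\eta\}}Qqg+C_\ep\Lambda^2 .
\]
Finally, $Qqg-P$ vanishes at $q=1$ and has derivative $bg(q^2-1)+(1+b)gQ$. Both terms
have the sign of $q-1$, so $Qqg-P\ge c(q-1)^2$ for $0\le q\le L'$.
\end{proof}

\begin{teo}\label{finite}
The measure $\mu$ is locally finite in $\Omega$.
\end{teo}

\begin{proof}
After rescaling, let $\Omega'=B_3$. We show that $\mu(B_1)<\infty$. Put
$f(q)=\min\{(q-k)^+/(1-k),1\}$. By Lemma \ref{alg} we can fix $k,\ep>0$ so small that
\[
\|\nabla f(q)\|^2\,dx\le(1-5\ep)\,d\mu .
\]
Let $1\le r<R\le2$, and let $\eta$ be a cutoff between $B_r$ and $B_R$, with
$\Lambda\le C/(R-r)$. Let $t\le c_1(R-r)$, where $c_1$ is small. Put
$t_1=t^{1-\kappa/2}$ and $t_2=t^{1-\kappa}$. Let $\zeta(u)$ be $0$ for $u\le t_1$, $1$
for $u\ge t_2$, and affine in $\log u$ in between. We apply Lemma \ref{basic} to
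\[
\phi=\eta\big[1-\zeta(u)(1-f(q))\big].
\]
Observe that $\{0<u<t\phi\}=\{0<u<t\eta\}$, and that $\nabla\phi=V_1+V_2+V_3$ with
\[
V_1=\eta\zeta\nabla f(q),\qquad V_2=-\eta(1-f)\zeta'\nabla u,\qquad
V_3=[1-\zeta(1-f)]\nabla\eta .
\]
Both $t\zeta'$ and $t|V_3|$ are as small as we wish when $c_1$ is small.

On $\{q\le k\}$ we have $V_1=0$, and $V_3=0$ unless $u<t_2$. Since $tV_2$ is a small
multiple of $\nabla u$, the convexity of $B$ in $z$ gives
\[
B^*(\nabla u,t\nabla\phi)\le
Ct^2\eta^2\zeta'^2+C(t\Lambda)^{1+\kappa}\chi_{B_2\cap\{u<t_2\}} .
\]
By Lemma \ref{first}, the integral of the last term over $\Op$ is at most
$Ct^2\Lambda^2$.

On $\{q>k\}$, fix $z_0>0$ such that $2B^*\le(1+\ep)\|z\|^2$ for $|z|\le3z_0$. Let
$s=4/\kappa$. Treating separately the cases $t|V_1|\le z_0$ and $t|V_1|>z_0$, we find
\[
2t^{-2}B^*(\nabla u,t\nabla\phi)\le
(1+\ep)^2\|V_1\|^2+C|V_2|^2+C\Lambda^2+Ct^{s-2}|V_1|^s .
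\]
Let $x\in B_2$ with $u(x)\ge t_1$ and $q(x)\ge k$. By the interior $C^{1,\alpha}$
estimate, $q\ge k/2$ in $B_{ct_1}(x)$. After rescaling this ball to unit size, the
$a_{ij}$ have a fixed modulus of continuity. By \cite[Theorem 9.11]{GT}, the mean of
$|D^2u|^s$ over the ball of half the radius is at most $Ct_1^{-s}$. A covering gives
$t^{s-2}\int|V_1|^s\le Ct^{s-2}t_1^{-s}=C$.

We now combine Lemmas \ref{basic} and \ref{bochner}. Since $1-f\le C|q-1|$,
\begin{equation}\label{it}
\ep\int_{\{u>t\}}\eta^2d\mu+\frac c{t^2}\int_{\{0<u<t\eta\}}(q-1)^2\le
C\Lambda^2+\frac C{\log^2t}\int_{\{t_1<u<t_2\}}\eta^2\frac{(q-1)^2}{u^2}.
\end{equation}
For $t_0>0$ let $X(r)=\sup_{t\ge t_0}t^{-2}\int_{B_r\cap\{0<u<t\}}(q-1)^2$. If
$t\ge t_0$, a dyadic decomposition bounds the last term of \eqref{it} by
$CX(R)/|\log t|$. The values $t>c_1(R-r)$ contribute at most $C(R-r)^{-2}$ to $X(r)$.
Thus, for small $c_1$,
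\[
X(r)\le\tfrac12X(R)+C(R-r)^{-2}.
\]
The usual iteration \cite[Lemma 6.1]{Gi} bounds $X(3/2)$ independently of $t_0$. Now use
\eqref{it} with $r=1$, $R=3/2$, and let $t\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{down}]
Only \eqref{stab} remains. We may assume $\psi\ge0$. We may also assume that $\psi=0$
where $q\le k$, for some $k>0$. Indeed, a cutoff $\chi(q)$ between $k$ and $2k$ satisfies
$\int_Kq^2\|\nabla\chi(q)\|^2\le C\mu(K\cap\{q<2k\})$, which tends to $0$ with $k$.

Let $\phi=q\psi$ and $w=(\phi-u/t)^+$. By Theorem \ref{finite},
$\zeta=(\phi^2-w^2)/q$ belongs to $W^{1,2}(\Op)$. Also $0\le\zeta\le Cu/t$, so
\eqref{qeq} holds for $\zeta$ by truncation. We have
$\phi\nabla\phi-w\nabla w=(\phi-w)\nabla\phi+t^{-1}w\nabla u$, and $w\to0$ pointwise as
$t\to0$. By dominated convergence,
\[
\int\langle\nabla q,\nabla(q\psi^2)\rangle+S\psi^2
=-\lim_{t\to0}\frac2t\int\frac wq\langle\nabla q,\nabla u\rangle
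=-\lim_{t\to0}\frac2t\int w\,\sigma\cdot\nabla\log g .
\]
By \eqref{parts} with $m=w\log g$, the last expression is the limit of
\[
\frac2t\int_{\{0<u<t\phi\}}\log g\;\sigma\cdot\nabla\phi
-\frac2{t^2}\int_{\{0<u<t\phi\}}qg\log g .
\]
The first term tends to $0$ by Lemma \ref{hardy}. For the second, $qg\log g\ge P$,
because the difference vanishes at $q=1$ and has derivative $(1+b)g\log g$. Lemma
\ref{basic} and dominated convergence now give
\[
\int\langle\nabla q,\nabla(q\psi^2)\rangle+S\psi^2\le\int\|\nabla(q\psi)\|^2 .
\]
This is \eqref{stab}, since
$\|\nabla(q\psi)\|^2-\langle\nabla q,\nabla(q\psi^2)\rangle=q^2\|\nabla\psi\|^2$.
\end{proof}

\begin{remark}\label{classical}
For a classical solution, integration by parts shows that the left side of the last
inequality is $\int_\Gamma H\phi^2$, where $H=\dv n$ is the mean curvature. So the usual
stability inequality $\int_\Gamma H\phi^2\le\int\|\nabla\phi\|^2$ implies (4). It is
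enough to assume it for $\phi$ vanishing near the critical points of $u$.
\end{remark}

\section{The singular perturbation problem}\label{secflame}

In this section we prove Theorem \ref{flame}. Let $u^\ep=u^{\ep_j}$ and $u$ be as in its
statement. By Lemma \ref{conv}, $\nabla u^\ep\to\nabla u$ locally in measure, and $u$
satisfies (1). In view of Theorem \ref{down}, the next two lemmas complete the proof.

\begin{lema}
The function $u$ is a downward minimizer.
\end{lema}

\begin{proof}
Let $\Omega'\subset\subset\Omega$ be smooth. Let $h$ minimize
\[
\int_{\Omega'}\Big(G(|\nabla h|)+\int_0^h\beta_\ep(\min\{s,u^\ep(x)\})\,ds\Big)dx
\]
among functions with the boundary values of $u^\ep$. Then
$\L h=\beta_\ep(\min\{h,u^\ep\})$. Testing with $(h-u^\ep)^+$ and with $h^-$ gives
$0\le h\le u^\ep$, so $h=u^\ep$ by minimality. Hence $u^\ep$ minimizes
$\int_{\Omega'}G(|\nabla v|)+\int_0^v\beta_\ep$ among functions $v\le u^\ep$ with the
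same boundary values.

Let $0\le m\le u$ be Lipschitz with compact support. Let $\eta\ge0$ be a cutoff equal to
$1$ on that support, let $s>0$, and take $v=(u^\ep-m-s\eta)^+$. Then
$\int_v^{u^\ep}\beta_\ep\ge0$ everywhere, and this quantity tends to $\lambda$ on
$\{m=u>0\}$. Therefore
\[
\lambda|\{m=u>0\}|\le\int G(|\nabla(u-m-s\eta)|)-G(|\nabla u|).
\]
Now let $s\to0$.
\end{proof}

A bound of the following type appears in \cite{MW2}. We give a proof that uses only
\eqref{cond}.

\begin{lema}
The function $u$ satisfies {\rm(2)}.
\end{lema}

\begin{proof}
Suppose that the upper limit at $x_0\in\Gamma$ is $\ell>1$, attained along $y_i\to x_0$.
Let $z_i\in\Gamma$ be nearest to $y_i$, and $d_i=|y_i-z_i|$. A subsequence of
$u(z_i+d_ix)/d_i$ converges to a function $u_0$ with $u_0(0)=0$ and
$|\nabla u_0|\le\ell$. It is a positive solution in a unit ball whose boundary contains
$0$, and $|\nabla u_0|=\ell$ at the center. By \eqref{smp}, $u_0$ is affine on the
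corresponding component of $\{u_0>0\}$. So $u_0\ge\ell x_N^+$ after a rotation. By a
diagonal argument, $u_0$ is the uniform limit in $\overline B_1$ of solutions $v_i\ge0$ of
\eqref{Pe}, with parameters $\ep_i$.

Fix $1<\ell'<\ell$, and $s>0$ such that $P(s)+\lambda+2s\ell'<P(\ell')$. Define $\Theta$
on $[0,2]$ by
\[
\Theta(0)=0,\qquad P(\Theta')=P(s)+\int_0^\Theta\beta_{\ep_i}+s\Theta .
\]
Then $s\le\Theta'<\ell'$ and $(g(\Theta'))'=\beta_{\ep_i}(\Theta)+s$. Extend $\Theta$ to
negative arguments as a $C^2$ function with $\Theta'>0$. Let $h(x)=R-|x-Re_N|$, where
$(N-1)g(\ell)<s(R-1)$. For $a\le1$, the function $\Theta(h+a)$ is a strict subsolution of
\eqref{Pe} at the points of $B_1$ where $h+a\ge0$.

We have $h\le x_N$, and $x_N\ge1/(2R)$ on $\partial B_1\cap\{h\ge0\}$. So there is
$a_0\in(0,1)$ such that $\ell'(h+a_0)<v_i$ on $\partial B_1\cap\{h+a_0\ge0\}$ for all
large $i$. Increase $a$ from $-1$ to $a_0$. At a first contact between $\Theta(h+a)$ and
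$v_i$ we would have $h+a\ge0$. The contact point would then be interior, contrary to the
comparison principle. Hence $v_i(0)\ge sa_0$, which contradicts $u_0(0)=0$.
\end{proof}

\section{Caccioppoli inequalities for stable weak solutions}\label{seccacc}

In this section $u$ is a stable weak solution, with $q\le L$ near the supports of all
test functions. Constants are again universal. By \eqref{stab} and Lemma \ref{alg},
\begin{equation}\label{sz}
\int\eta^2d\mu\le C\int|\nabla\eta|^2
\end{equation}
for Lipschitz $\eta$ with compact support. In particular Lemma \ref{hardy} applies.

We call a function of $(x,p)$ \emph{admissible} if it is smooth, vanishes for $x$
outside a compact subset of $\Omega$, and vanishes for $p$ near $0$. Such functions are
always evaluated at $p=\nabla u(x)$, and $\nabla$ is the gradient of the composition. The
next lemma is the linearized free boundary condition in weak form.

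\begin{lema}\label{neumann}
If $Y$ is an admissible vector field with $Y\cdot p=0$ for $|p|=1$, then
\[
\int\sum_k\langle\nabla u_k,\nabla Y_k\rangle=0 .
\]
\end{lema}

\begin{proof}
Fix a smooth nondecreasing function $\omega$, equal to $0$ on $(-\infty,1]$ and to $1$
on $[2,\infty)$. Test \eqref{lin} with $\omega(u/t)Y_k$. Since
$\langle\nabla u_k,\nabla u\rangle=g'u_{kj}u_j=\partial_kP(q)$, the error term is
\[
\frac1t\int\omega'\Big(\frac ut\Big)Y\cdot\nabla P
=-\frac1t\int\omega'\Big(\frac ut\Big)P\dv Y
-\frac1{t^2}\int\omega''\Big(\frac ut\Big)P\;Y\cdot\nabla u .
\]
Here $|P|+|Y\cdot\nabla u|\le C_Y|q-1|$ and $|\dv Y|\le C_Y(1+|D^2u|)$. So, for some
$k>0$ and some compact $K$, the error is at most
\[
C_Y\int_{K\cap\{0<u<2t\}\cap\{q>k\}}\frac{(q-1)^2}{u^2}+1+|D^2u|^2 .
\]
This tends to $0$ with $t$, by \eqref{sz} and Lemma \ref{hardy}.
\end{proof}

The choice $Y=\zeta n$ shows that \eqref{qeq} holds for every admissible $\zeta$ that
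vanishes for $|p|=1$. The choice $Y=q\zeta V$, with $V=e_N-n_Nn$, gives
\begin{equation}\label{neq}
\int q^2\langle\nabla n_N,\nabla\zeta\rangle=\int S\,n_N\zeta
\end{equation}
for every admissible $\zeta$. Indeed, $\sum_kV_k\nabla u_k=q\nabla n_N$ and
$\sum_k\langle\nabla u_k,\nabla V_k\rangle=-\langle\nabla q,\nabla n_N\rangle-n_NS/q$.

Let $E=\{0,e_N,-e_N\}$ and $d=\dist(\nabla u,E)$.

\begin{teo}\label{tilt}
For every admissible $\xi\ge0$,
\[
\int\xi^2d\mu\le C\int d^2\,\|\nabla\xi\|^2 .
\]
\end{teo}

\begin{proof}
Write $n_N=\cos\vartheta$ with $0\le\vartheta\le\pi$, and let $\tau=\sin\vartheta$. Note
that $q\tau+q|q-1|\le Cd$. Almost everywhere on $\{\tau=0\}$ we have $\nabla n=0$, and
hence $D^2u=0$ by Lemma \ref{alg}. There we set $Z=0$.

Where $\tau>0$, let $m=(n_Nn-e_N)/\tau$. Complete $m,n$ to an orthonormal basis with
vectors $v_1,\dots,v_{N-2}$. With $M=D^2u$, put $Z=\sum_j\|Mv_j\|^2$. Then
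\[
\nabla q=Mn,\qquad q\nabla\vartheta=Mm,\qquad q^2\|\nabla\vartheta\|^2=S-Z .
\]
We claim that
\begin{equation}\label{point}
S\le C\big(\|\nabla q\|^2+Z\big),\qquad
q\,|\langle\nabla\vartheta,\nabla q\rangle|\le C\sqrt{SZ}.
\end{equation}
The first inequality is Lemma \ref{alg} with $v_N=m$. For the second, the equation reads
$M_{mm}+bM_{nn}=-\sum_jM_{jj}$ in this basis. Therefore
\[
\frac qg\langle Mm,Mn\rangle=M_{mn}(M_{mm}+bM_{nn})+\sum_jM_{jm}M_{jn}
=\sum_j\big(M_{jm}M_{jn}-M_{mn}M_{jj}\big).
\]
Each term contains an entry of some $Mv_j$, and the claim follows.

Let
\[
I=\int\xi^2S,\qquad
\mathcal R=\int d\,\xi\sqrt S\,\|\nabla\xi\|+d^2\|\nabla\xi\|^2 .
\]
Both are finite, by \eqref{sz}.

\emph{Step 1.} Take $\zeta=n_N\xi^2$ in \eqref{neq}. As $\nabla n_N=-\tau\nabla\vartheta$,
\begin{equation}\label{s1}
\Big|\int\xi^2\big[\tau^2(S-Z)-n_N^2S\big]\Big|\le C\mathcal R .
\end{equation}
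Since $\tau^2+n_N^2=1$, this and \eqref{point} give
\begin{equation}\label{s1b}
I\le2\int\xi^2\tau^2S+C\mathcal R
\le C\int\xi^2\big(\tau^2\|\nabla q\|^2+Z\big)+C\mathcal R .
\end{equation}

\emph{Step 2.} Take $\zeta=q(q-1)\tau^2\xi^2$ in \eqref{qeq}. Then
\[
\int(2q-1)\tau^2\xi^2\|\nabla q\|^2=-\int(q-1)\Big[\tau^2\xi^2S
+2q\tau\xi^2\langle\nabla q,\nabla\tau\rangle
+2q\tau^2\xi\langle\nabla q,\nabla\xi\rangle\Big].
\]
Write $2q-1=1+2(q-1)$ and use $\|\nabla q\|^2+q^2\|\nabla\tau\|^2\le CS$. We get
\begin{equation}\label{s2}
\int\xi^2\tau^2\|\nabla q\|^2\le C\int\xi^2\tau|q-1|S+C\mathcal R .
\end{equation}

\emph{Step 3.} Let $0<\ep<1$, and take $\psi=(\tau+\ep|q-1|)\xi$ in \eqref{stab}. Since
$\nabla\tau=n_N\nabla\vartheta$, the second inequality in \eqref{point} controls the
cross term, and
\[
\int\xi^2S\big(\tau^2+2\ep\tau|q-1|\big)\le
\int\xi^2\big[n_N^2(S-Z)+C\ep\sqrt{SZ}+C\ep^2S\big]+C\mathcal R .
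\]
Now $\tau^2S-n_N^2(S-Z)=Z+[\tau^2(S-Z)-n_N^2S]$. By \eqref{s1} and Young's inequality,
\begin{equation}\label{s3}
\int\xi^2\Big(\frac Z2+2\ep\tau|q-1|S\Big)\le C\ep^2I+C\mathcal R .
\end{equation}

Together, \eqref{s1b}, \eqref{s2} and \eqref{s3} give $I\le C\ep I+C\ep^{-1}\mathcal R$.
For a small universal $\ep$ we get $I\le C\mathcal R$. Young's inequality and Lemma
\ref{alg} finish the proof.
\end{proof}

The function $\xi$ in Theorem \ref{tilt} may depend on $\nabla u$. This allows us to
localize the estimate to the set where $\nabla u$ is away from $E$. Let
$0\le\theta\le1$ be smooth, equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$.
Define $\rho\ge0$ by
\[
\rho(p)^2=\theta(|p|)\,|p|^2+\big(1-\theta(|p|)\big)
\Big(\frac{|p'|^2}{|p|^2}+(|p|-1)^2\Big).
\]
The function $\rho^2$ is smooth and vanishes only on $E$. Near each $p_0\in E$ it equals
$|p-p_0|^2+O(|p-p_0|^3)$. Also $p\cdot D\rho=0$ on the unit sphere away from $E$. From
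now on $w=\rho(\nabla u)$, which is comparable to $d$.

\begin{teo}\label{cacc}
There is a universal $k_0>0$ such that, for $0<k\le k_0$ and $\eta\in C_0^\infty(\Omega)$,
$\eta\ge0$,
\[
\int_{\{w>k\}}\eta^2d\mu\le C\int_{\{w>k\}}\|\nabla\eta\|^2 .
\]
\end{teo}

\begin{proof}
Put
\[
A=\int_{\{k<w\le2k\}}\eta^2d\mu,\qquad A'=\int_{\{w>2k\}}\eta^2d\mu,\qquad
T=\int_{\{w>k\}}\|\nabla\eta\|^2 .
\]
Theorem \ref{tilt} with $\xi=\eta\,\omega(w/k)$ gives $A'\le CA+CT$, with $C$
independent of $k$.

Near $p_0\in E$ we have $D^2\rho=|p-p_0|^{-1}(\mathrm{Id}-v\otimes v)+O(1)$, where $v$
is the direction of $p-p_0$. So Lemma \ref{alg} gives
\[
\sum_{i,j}\rho_{ij}(\nabla u)\langle\nabla u_i,\nabla u_j\rangle\,dx\ge
\Big(\frac cw-C\Big)d\mu\qquad\text{on }\{w>0\}.
\]
Apply Lemma \ref{neumann} to $Y=\eta^2\varphi(\rho)D\rho$, where $\varphi\ge0$ is
smooth, nondecreasing and zero on $[0,k]$. Discard the nonnegative term
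$\eta^2\varphi'\|\nabla w\|^2$, and let $\varphi$ increase to $\chi_{(k,\infty)}$. We
obtain
\[
\frac c{2k}A\le C(A+A')+C\sqrt{(A+A')T}\le CA+CT .
\]
For small $k$ this gives $A\le CT$, and then $A'\le CT$.
\end{proof}

\section{Regularity of the free boundary}\label{secreg}

In this section we prove Theorems \ref{sheet} and \ref{main}. We first pass from
closeness of $\nabla u$ to $E$ in measure to uniform closeness.

\subsection{Separation of the sheets}

\begin{lema}\label{degiorgi}
Let $u$ be a stable weak solution in $B_2$ with $0\in\Gamma$. For $0<k\le k_0$ there is
$\ep(k)>0$, depending also on $N,\delta,g_0$, such that $|B_1\cap\{w>k/2\}|\le\ep(k)$
implies $w\le k$ in $\Op\cap B_{1/2}$.
\end{lema}

\begin{proof}
On $B_1\cap\{w>k/2\}$ we have $ck\le q\le L$. So $\|\cdot\|$ is comparable there to the
Euclidean norm, with constants depending on $k$. Let
\[
k_j=k(1-2^{-j-1}),\qquad r_j=\tfrac12+2^{-j-1},\qquad A_j=\Op\cap B_{r_j}\cap\{w>k_j\}.
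\]
Take a cutoff $\eta$ between $B_{r_{j+1}}$ and $B_{r_j}$, and put
$f=\eta\min\{(w-k_j)^+,k_{j+1}-k_j\}$. By Theorem \ref{cacc} and the Cauchy--Schwarz
inequality,
\[
\int_{\Op}|\nabla f|\le C\int_{A_j}|\nabla\eta|+\eta|D^2u|\le C_k2^j|A_j| .
\]
The function $f\omega(u/t)$ has compact support in $\Op$. By \eqref{parts},
\[
\frac1t\int f\,\omega'\Big(\frac ut\Big)q\le\frac{C_k}t\int f\,\omega'\Big(\frac ut\Big)qg
=-C_k\int\omega\Big(\frac ut\Big)\sigma\cdot\nabla f\le C_k\int_{\Op}|\nabla f| .
\]
Apply Sobolev's inequality in $\R^N$ to $f\omega(u/t)$ and let $t\to0$. Since
$f=k2^{-j-2}$ on $A_{j+1}$,
\[
|A_{j+1}|^{\frac{N-1}N}\le C_k4^j|A_j| .
\]
Hence $|A_j|\to0$ if $|A_0|$ is small. The lemma follows, as $w$ is continuous in $\Op$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sheet}]
We may take $e=e_N$. Fix a small universal $\nu\le1/12$. If $\ep_0$ is small, Lemma
\ref{degiorgi} shows that $\Op\cap B_{1/2}$ is the disjoint union of three open sets
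$D_0,D_+,D_-$, on which $\nabla u$ is within $\nu$ of $0$, $e_N$, $-e_N$ respectively.
The functions $u_0=u\chi_{D_0}$ and $u_\pm=u\chi_{D_\pm}$ are Lipschitz in $B_{1/2}$.

By (3), $\int_{K\cap D_0\cap\{u<t\}}qg=o(t)$. Use \eqref{parts} with
$m=\varphi\min\{u_0/t,1\}$, where $\varphi\in C_0^\infty(B_{1/2})$, and let $t\to0$. We
find $\L u_0=0$ in $B_{1/2}$. Since $u_0(0)=0$, Harnack's inequality gives
$D_0=\emptyset$.

Suppose that $D_+$ meets $B_{1/8}$. The set $D_-$ is treated in the same way. As
$0\notin D_+$, the boundary of $D_+$ also meets $B_{1/8}$. The function $u_+$ is
nondecreasing in every direction $v$ with $v_N\ge2\nu|v'|$. So, in the cylinder
$\{|x'|<1/4,\ |x_N|<1/4\}$, the set $D_+$ is the epigraph of a $2\nu$-Lipschitz function
$f_+$, with $|f_+|\le3/16$.

We use the hodograph transform of \cite{KN}. Define $f$ on $\{|x'|<1/4,\ 0<t<1/20\}$ by
$u_+(x',f(x',t))=t$. Then $\nabla u=p(\nabla f)$, where $p(z)=(-z',1)/z_N$, and
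$|\nabla f-e_N|\le C\nu$. Let $F(z)=z_N\big(G(|p(z)|)+\lambda\big)$. A computation gives
\[
DF(\nabla f)=(-\sigma',-P),\qquad D^2F=z_N\,(Dp)^T(a_{ij})\,Dp ,
\]
with $a_{ij}$ evaluated at $p(z)$. Since $Dp(e_N)=-\mathrm{Id}$, the eigenvalues of
$D^2F$ have universal positive bounds near $e_N$. In $D_+$ we have
$\dv\big((G(q)+\lambda)e_N-u_N\sigma\big)=0$. Testing with $\varphi(x',u(x))$ and
changing variables, we get
\[
\int DF(\nabla f)\cdot\nabla\varphi\,dx'dt=0
\]
for $\varphi$ with compact support. By (3), $s^{-1}\int_{\{t<s\}}|P|\,dx'dt\to0$. So the
identity also holds when $\varphi$ does not vanish on $\{t=0\}$.

It follows that the difference quotients of $f$ in $x'$ solve uniformly elliptic linear
equations with homogeneous conormal condition. By even reflection, De Giorgi's theorem
and Caccioppoli's inequality,
\[
\int_{B_r(y)\cap\{t>0\}}|\nabla\nabla_{x'}f|^2\le Cr^{N-2+2\alpha}
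\]
for $|y'|\le1/6$, $0\le y_N\le1/40$ and small $r$, with $\alpha$ universal. The equation
gives the same bound for $f_{tt}$. By Morrey's lemma, $f$ is $C^{1,\alpha}$ up to $t=0$,
with universal bounds. Then (3) gives $q=1$ on the graph of $f_+=f(\cdot,0)$. Together
with the interior estimates, this proves the theorem and fixes $\alpha$ and $C_0$.
\end{proof}

\subsection{The size of the singular set}

\begin{lema}\label{epsreg}
There are universal $\ep_1,\theta_1>0$ with the following property. Let $u$ be a stable
weak solution, $x\in\Gamma$, $B_{4r}(x)\subset\Omega$ and $\mu(B_r(x))\le\ep_1r^{N-2}$.
Then $x$ is regular at scale $\theta_1r$.
\end{lema}

\begin{proof}
Otherwise, after rescaling, there are stable weak solutions $u_j$ in $B_{4j}$, for
functions $g_j$ satisfying \eqref{cond}, such that $\mu_j(B_j)\to0$ and $0$ is a free
boundary point that is not regular at scale $1/8$. By Lemmas \ref{lip} and \ref{conv}, a
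subsequence converges to a function $u$ on $\R^N$ with $u(0)=0$, and the gradients
converge as in Lemma \ref{conv}.

Since $\mu_j\to0$, $\nabla u$ is locally constant in $\{u>0,\ \nabla u\ne0\}$. By
continuity it is constant on each component of $\{u>0\}$. Each component has nonempty
boundary, on which $u=0$, so it is a half-space. There are at most two of them, and they
are parallel. By Lemma \ref{hardy} and Fatou's lemma, the slope of $u$ in each one is
$1$. Hence $\nabla u\in\{0,e,-e\}$ almost everywhere, for some unit vector $e$. So
Theorem \ref{sheet} applies to $u_j$ for large $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) For $0<r<1/2$ let
\[
\Sigma=\{x\in\Gamma\cap B_1:\ \mu(B_s(x))>\ep_1s^{N-2}\text{ for all }s\in[r,1/2]\}.
\]
By Lemma \ref{epsreg}, $\Sigma$ contains $B_1\cap\Sing_{\theta_1r}$. Let $T_s$ be the
open $s$-neighborhood of $\Sigma$. Choosing a maximal family of disjoint balls of radius
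$s$ centered on $\Sigma$, we get
\begin{equation}\label{vitali}
|T_s|\le Cs^2\mu(T_s)\qquad\text{for }r\le s\le1/2 .
\end{equation}
Let $J\ge1$ be an integer with $r\le2^{-J}s$. Use \eqref{sz} with $\eta$ equal to $1$ on
$T_{2^{-J}s}$, to $0$ outside $T_s$, and affine in $\log\dist(\cdot,\Sigma)$ in between.
By \eqref{vitali},
\[
\mu(T_{2^{-J}s})\le\frac C{J^2}\sum_{i=0}^{J-1}\frac{|T_{2^{-i}s}|}{(2^{-i}s)^2}
\le\frac CJ\,\mu(T_s).
\]
Fix a universal $J$ with $C/J\le1/2$. Since $\mu(T_{1/2})\le C$ by \eqref{sz}, iteration
gives $\mu(T_r)\le Cr^\gamma$ with $\gamma=1/J$. By \eqref{vitali},
$|T_r|\le Cr^{2+\gamma}$, which yields the estimate in (a). Consequently
$B_1\cap\Sing_r$ is covered by at most $Cr^{2+\gamma-N}$ balls of radius $2r$. This gives
the dimension bound. For $N=2$ it shows that $B_1\cap\Sing_r$ is empty for a universal
$r$.

(b) We may take $x_0=0$ and $r=4$. If $\sup_{B_4}u$ is small enough, then by \eqref{flux}
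$\nabla u$ is small in measure in $B_1$. By Theorem \ref{sheet}, $0$ is regular at scale
$1/8$. But then $\sup_{B_{1/8}}u\ge1/16$.

(c) Let $u_j(x)=u(x_0+r_jx)/r_j$, where $r_j\to0$ and $|B_1\cap\{u_j=0\}|\to0$. A
subsequence converges to $u_\infty$, and $|\nabla u_\infty|\le1$ by (2). We may assume
that, for each $i$, the closures of $B_1\cap\Sing_{2^{-i}}(u_j)$ converge in Hausdorff
distance to a compact set $K_i$, possibly empty. By (a), $K=\bigcap_iK_i$ satisfies
$\mathcal H^{N-1}(K)=0$. So $B_1\setminus K$ is connected.

Let $y\in B_1\setminus K$. Along a subsequence, one of two cases occurs. In the first,
$u_j>0$ in a fixed neighborhood of $y$, and $u_\infty$ is a solution there. In the
second, $y$ is a limit of free boundary points that are regular at a fixed scale. Since
the measure of the zero sets tends to $0$, both sheets are then present, and near $y$
they converge to the same $C^{1,\alpha}$ graph. The function equal to $u_\infty$ above
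this graph and to $-u_\infty$ below it is $C^1$, with gradient of length $1$ on the
graph. So it is a solution.

In both cases $u_\infty=|v|$ near $y$, with $\L v=0$ and $|\nabla v|\le1$. The function
$|\nabla v|$ is well defined and continuous on $B_1\setminus K$. By \eqref{smp}, the set
where it equals $1$ is open and closed. If this set is nonempty, $u_\infty^2$ is locally
the square of an affine function of slope $1$, and so $u_\infty=|x\cdot e|$ in $B_1$. If
it is empty, the second case never occurs, and $u_\infty$ is a solution in
$B_1\setminus K$. As $u_\infty$ is Lipschitz and $\mathcal H^{N-1}(K)=0$, it is a solution
in $B_1$, and $u_\infty\equiv0$ there by Harnack's inequality. Either way, Lemma
\ref{conv} shows that Theorem \ref{sheet} applies to $u_j$ for large $j$. Thus
$x_0\notin\Sing$.
\end{proof}

\end{document}
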